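# Rigidity of Euclidean nets in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that a complete, connected, $n$-dimensional Riemannian manifold $M$ contains an isometric copy of a net in $\mathbb R^n$. Eilat and Klartag showed that $M$ is Euclidean when $n=2$. We prove that $M$ is Euclidean when $n=3$, and in every dimension if its volume growth is subexponential. The main tool is a monotonicity formula for manifolds without conjugate points, which extends the area growth theorem of Bangert and Emmerich to all dimensions. It follows that a subset of $\mathbb Z^4$ that strictly contains $\mathbb Z^3\times\{0\}$ has no isometric embedding in a complete Riemannian $3$-manifold.

## 1 Introduction

The distances between the points of a discrete subset of a Riemannian manifold seem to say little about the metric between these points. Eilat and Klartag [EK] discovered that they may nevertheless determine it: a complete, connected surface that contains an isometric copy of a planar net is the Euclidean plane. They left open whether this holds in higher dimensions.

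A *net* is a discrete set $L\subseteq\mathbb R^n$ with $\sup_y \operatorname{dist}(y,L)<\infty$. An *isometric embedding* of $L$ in a Riemannian manifold $M$ is a map $\iota:L\to M$ with $d(\iota(x),\iota(y))=|x-y|$, where $d$ is the Riemannian distance. We write $D(p,r)$ for the open geodesic ball and $V(p,r)$ for its volume. Our main result is the following.

**Theorem 1.1.** *Let $M$ be a complete, connected, $n$-dimensional Riemannian manifold in which some net in $\mathbb R^n$ embeds isometrically. Assume that either*

*(a) $n\le 3$, or*

*(b) $\log V(p,r)=o(r)$ as $r\to\infty$, for some $p\in M$.*

*Then $M$ is isometric to $\mathbb R^n$.*

Under the first sentence of the theorem, any lower bound on the Ricci curvature implies (b); see the remark after Proposition 2.3. We have not been able to remove assumption (b) when $n\ge4$. The strongest earlier result for $n\geq 3$ that we know of is due to Eilat [E], who proved that the image of the net is a net in $M$ and that all geodesics of $M$ are minimizing.

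**Corollary 1.2.** *Suppose that $X\subseteq\mathbb R^4$ contains a net of some affine hyperplane and a point outside that hyperplane. Then $X$ has no isometric embedding in a complete Riemannian manifold of dimension at most $3$.*

Thus the asymptotic Riemannian dimension of $(\mathbb Z^3\times\{0\})\cup\{(0,0,0,1)\}$, in the sense of [EK], equals $4$. Our argument also applies to sparser sets, namely discrete sets $L\subseteq\mathbb R^n$ with

$$\operatorname{dist}(y,L)=o\big(\sqrt{|y|}\big)\qquad\text{as } |y|\to\infty. \tag{1}$$

By the Borel–Cantelli lemma, a Poisson process of constant intensity satisfies (1) almost surely.

**Theorem 1.3.** *Let $M$ be a complete, connected, $n$-dimensional Riemannian manifold in which a discrete set $L\subseteq \mathbb R^n$ satisfying (1) embeds isometrically. If $n\le3$, or if $\liminf_{r\to\infty}V(p,r)/r^n<\infty$, then $M$ is isometric to $\mathbb R^n$.*

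Call a complete, connected Riemannian manifold *straight* if all of its geodesics are minimizing. Equivalently, it is simply connected and has no conjugate points. The results above rest on two theorems about straight manifolds. Write $\omega_n$ for the volume of the Euclidean unit ball.

**Theorem 1.4.** *Let $M$ be a straight $n$-dimensional manifold and let $p\in M$. Then the limit*

$$\lim_{r\to\infty}\frac{V(p,r)}{\omega_nr^n}$$

*exists in $[1,\infty]$. It equals $1$ if and only if $M$ is isometric to $\mathbb R^n$.*

**Theorem 1.5.** *Let $M$ be a straight $n$-dimensional manifold. Suppose that for some $r_k\to\infty$ the spaces $(M,d/r_k,p)$ converge to $\mathbb R^n$ in the pointed Gromov–Hausdorff sense. If $n\le3$, or if $\liminf_{r\to\infty}V(p,r)/r^n<\infty$, then $M$ is isometric to $\mathbb R^n$.*

The key step is Theorem 1.4. To prove it we construct a function on the unit tangent bundle whose integral along every geodesic is non-negative, and whose fiber averages depend only on the distance from $p$. This yields a monotone quantity. It then remains to bound the volume growth from above. We first obtain a crude bound, from (b) in Section 4 and from linking numbers in Section 5. In Section 6 we show that a crude bound implies the sharp one.

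With a lower limit in place of the limit, Theorem 1.4 was proved by Croke [C2] for universal covers of closed manifolds, and by Bangert and Emmerich [BE] for surfaces. For surfaces, the existence of the limit and uniform area bounds appear in Chen and Ge [CG], who also integrate a consequence of the triangle inequality over the space of geodesics. Theorem 1.4 shows in particular that a metric on $\mathbb R^n$ without conjugate points is flat if it tends to the Euclidean metric at infinity. Guillarmou, Mazzucchelli and Tzou [GMT] proved this assuming an asymptotic expansion with decay of order greater than two.

Several ideas below are borrowed. The averaging argument of Section 4 adapts the proof of the Hopf conjecture by Burago and Ivanov [BI]. The inequality in Section 5 follows the Euclidean formulae of Pohl [P] and of Banchoff and Pohl [BP]; see Hoisington [H] for related results in non-positive curvature. The use of a maximal function in Section 6 is modeled on Cheeger and Colding [CC].

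Throughout, metrics are smooth, $n\ge2$, and geodesics have unit speed. We write $\gamma_w$ for the geodesic with initial velocity $w$. The letters $c,C$ denote positive constants that may change from line to line. In a straight manifold every exponential map is a diffeomorphism. Hence $d$ is smooth off the diagonal, balls are contractible, and winding numbers of $(n-1)$-cycles around points are defined.

## 2 No conjugate points

In this section $M$ is complete, connected and $n$-dimensional, and $L$ is a discrete set satisfying (1) that embeds isometrically in $M$. We assume that $0\in L$ and regard $L$ as a subset of $M$. For nets, Propositions 2.1 and 2.3 are due to Eilat [E]. We include proofs since we need them under (1). Set

$$\delta(R)=1+\sup_{|y|\le R}\operatorname{dist}(y,L)=o(\sqrt R).$$

Every isometric image of $\{(s,y)\in\mathbb R\times\mathbb R^{n-1} : s>0,\ |y|\le\delta(4s)\}$ meets $L$. Indeed, for large $s$ the image of $(2s,0)$ has norm at most $4s$, so its distance from $L$ is less than $\delta(4s)<s$. Thus $L$ satisfies condition (QN1) of [EK], and the following facts hold [EK, Lemma 2.5, Proposition 3.7, Corollary 4.1, Proposition 4.3].

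**(F1)** For $q\in L$ and $v\in S^{n-1}$ there is a complete minimizing geodesic $\gamma_{q,v}$ with $\gamma_{q,v}(0)=q$. The map $v\mapsto\dot\gamma_{q,v}(0)$ is continuous, odd and onto the unit sphere $S_qM$. The map $\exp_q$ is a diffeomorphism.

**(F2)** For $v\in S^{n-1}$ there is a $C^1$-function $B_v:M\to\mathbb R$ with $|\nabla B_v|\equiv1$ and $B_v(\gamma_{q,v}(t))=\langle q,v\rangle+t$ for all $q\in L$ and $t\in\mathbb R$.

Write $F(v)=\dot\gamma_{0,v}(0)$. Being odd, $F$ has non-zero degree.

**Proposition 2.1.** *The manifold $M$ is straight.*

*Proof.* Fix $x_0\in M$ and $\rho>d(0,x_0)+1$. For large $R$ and $u\in S^{n-1}$ let

$$L_u=\{q\in L : |q-Ru|<\delta(R)\},$$

which is non-empty. Below, $o(1)$ refers to $R\to\infty$ and is uniform in all other variables.

Let $q,q'\in L_u$ and $x\in \overline D(0,\rho)$. By (F1) we may write $x=\gamma_{q,v}(-t)$ with $t=d(x,q)$. Then $\langle q,v\rangle=B_v(x)+t\ge|q|-2\rho$, and hence $|v-u|\le C/\sqrt R$. Therefore

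$$d(x,q')\ge B_v(q')-B_v(x)=d(x,q)+\langle q'-q,v\rangle= d(x,q)+\langle q'-q,u\rangle+o(1).$$

Exchanging $q$ and $q'$, we obtain

$$d(x,q')-d(x,q)=\langle q'-q,u\rangle+o(1)\qquad\text{for } x\in \overline D(0,\rho). \tag{2}$$

For $x\in K:=\overline D(0,\rho-1)$ let $\theta(x,q)\in S_xM$ be the direction from $x$ to $q$. It is continuous in $x$. Put $x_+=\exp_x\theta(x,q)$ and $x_-=\exp_x(-\theta(x,q'))$. The geodesic through $x$ and $q'$ is minimizing, so by (2) at $x$ and at $x_+$,

$$d(x_-,x_+)\ge 1+d(x,q')-d(x_+,q')=1+d(x,q)-d(x_+,q)+o(1)=2+o(1).$$

For $w,w'\in S_xM$ we have $d(\exp_x w,\exp_x(-w'))<2$ unless $w=w'$. By compactness, $|\theta(x,q)-\theta(x,q')|=o(1)$.

Choose a finite, continuous partition of unity $(\chi_q)$ on $S^{n-1}$ such that $\chi_q(u)>0$ only if $q\in L_u$. Define

$$F_x(u)=\sum_q\chi_q(u)\,\theta(x,q)\in T_xM .$$

Then $F_x(u)=\theta(x,q)+o(1)$ for every $q\in L_u$. In particular $F_x$ does not vanish, and the degree of $F_x/|F_x|$ is constant along a path in $K$ from $0$ to $x_0$. By (F2) we have $\theta(0,q)=F(q/|q|)$, so $F_0=F+o(1)$. Hence $F_{x_0}/|F_{x_0}|$ has non-zero degree for large $R$, and it is onto.

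It follows that the vectors $\theta(x_0,q)$ are dense in $S_{x_0}M$. Each is tangent to a complete minimizing geodesic, and limits of minimizing geodesics are minimizing. ∎

The next lemma is a cubical version of a construction in [E].

**Lemma 2.2.** *Let $Q\subseteq\mathbb R^n$ be a box made of cubes of a grid, and let $\Phi$ map its vertices into a straight manifold. Suppose that the vertices of each cube have images at mutual distances at most $\Delta$. Then $\Phi$ extends continuously to $Q$, so that grid edges go to geodesic segments and the image of each cube lies within $2^n\Delta$ of the image of each of its vertices.*

*Proof.* Interpolate along geodesics in the first coordinate, then in the second, and so on. Geodesic segments depend continuously on their endpoints. Each step at most doubles the largest distance from the image of a given vertex. ∎

**Proposition 2.3.** *We have $d(x,L)=o(d(0,x))$ as $x\to\infty$ in $M$. Consequently $(M,d/r,0)$ converges to $\mathbb R^n$ as $r\to\infty$. If $L$ is a net, then $\sup_{x\in M}d(x,L)<\infty$.*

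*Proof.* Let $R$ be large and put $\delta=\delta(2\sqrt nR)$. Let $Q$ be the smallest cube $[-j\delta,j\delta]^n$, with $j$ an integer, that contains the ball of radius $R$. Send each point of $Q\cap\delta\mathbb Z^n$ to a point of $L$ at Euclidean distance less than $\delta$, and extend by Lemma 2.2. For each $y\in Q$ there is then $q\in L$ with

$$|y-q|+d(\Phi(y),q)\le C\delta,\qquad C=C(n).$$

For $u\in S^{n-1}$ write $\Phi(Ru)=\gamma_{0,v}(t)$ with $t\geq 0$. Then

$$R-C\delta\le t=B_v(\Phi(Ru))\le R\langle u,v\rangle+C\delta .$$

Hence $|u-v|\to0$ uniformly as $R\to\infty$. So the cycle $u\mapsto\Phi(Ru)$ avoids $D(0,R/2)$ and has winding number $\deg F\ne0$ around $0$. Therefore $\Phi(Q)\supseteq D(0,R/2)$, and $d(x,L)\le C\delta$ on this ball. ∎

If $L$ is a net, Proposition 2.3 shows that $D(0,r)$ is covered by $O(r^n)$ balls of a fixed radius. By Bishop's inequality, a lower bound on the Ricci curvature then gives $V(0,r)=O(r^n)$.

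## 3 Volume growth

From now on $M$ is straight. Let $\mu$ be the Liouville measure on the unit tangent bundle $SM$, normalized so that each fiber has mass one. It is invariant under the geodesic flow, and this flow is free and proper. Hence the space $\mathcal G$ of oriented complete geodesics carries a measure $d\gamma$ for which Santaló's formula holds:

$$\int_{SM}f\,d\mu=\int_{\mathcal G}\int_{\mathbb R}f(\dot\gamma(t))\,dt\,d\gamma. \tag{3}$$

Fix $p\in M$ and abbreviate $r=d(p,\cdot)$ and $V(b)=V(p,b)$. Let $N(b)$ be the measure of the set of geodesics that meet $\overline D(p,b)$. Such a geodesic spends time at most $2b$ in this ball, and at least $2b$ in $\overline D(p,2b)$. Thus

$$V(b)\le 2b\,N(b)\le V(2b). \tag{4}$$

For $b>0$ define $\psi_b:SM\to\mathbb R$ by

$$\psi_b(w)=\begin{cases}-1, & r\le b,\\[4pt] \Big(\dfrac{r\,|\langle\nabla r,w\rangle|}{\sqrt{r^2-b^2}}-1\Big)_+, & r>b,\end{cases}$$

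and set $\mathcal A_b(\gamma)=\int_{\mathbb R}\psi_b(\dot\gamma)\,dt$. Along a geodesic we write $\beta=r^2(1-\dot r^2)$.

**Lemma 3.1.** *Let $\gamma\in\mathcal G$ and $b>0$.*

*(i) If $\gamma$ misses $\overline D(p,b)$, then $\psi_b\ge0$ along $\gamma$. If moreover $\mathcal A_b(\gamma)=0$, then $\beta\ge b^2$ along $\gamma$.*

*(ii) If $\gamma$ meets $\overline D(p,b)$, then for every $R>2b$,*

$$\int_{\{r<R\}}\psi_b(\dot\gamma)\,dt\ge-\frac{2b^2}{R}.$$

*Furthermore $\mathcal A_b(\gamma)\ge0$. If $\mathcal A_b(\gamma)=0$, then $\beta\le b^2$ wherever $r>b$.*

*Proof.* Where $r>b$, put $\sigma=\sqrt{r^2-b^2}$. There $\psi_b+1=\max\{|\dot\sigma|,1\}$, and $|\dot\sigma|-1$ has the sign of $b^2-\beta$. This proves (i).

For (ii), let $t_-\le t_+$ be the first and last times at which $r\le b$. Since $\gamma$ is minimizing, $t_+-t_-\le 2b$, so $r\le2b$ on $[t_-,t_+]$. Let $T_-<t_-$ and $T_+>t_+$ be the nearest times at which $r=R$. Define a non-negative function

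$$e=\begin{cases}\psi_b+1+\dot\sigma, & t<t_-,\\ \psi_b+1, & t_-\le t\le t_+,\\ \psi_b+1-\dot\sigma, & t>t_+.\end{cases}$$

Since $\gamma$ is minimizing, $T_+-T_-\le2R$. Therefore

$$\int_{T_-}^{T_+}\psi_b\,dt=2\sqrt{R^2-b^2}-(T_+-T_-)+\int_{T_-}^{T_+}e\,dt\ \ge\ -\frac{2b^2}R+\int_{T_-}^{T_+}e\,dt .$$

Outside $[T_-,T_+]$ we have $\psi_b\ge0$, and the first claim follows. Letting $R\to\infty$ gives $\mathcal A_b(\gamma)\ge\int_{\mathbb R}e\,dt\geq 0$. If $\mathcal A_b(\gamma)=0$, then $e=0$ almost everywhere. This forces $r\le b$ on $[t_-,t_+]$ and $|\dot\sigma|\ge1$ outside it. ∎

We next compute the fiber averages of $\psi_b$. When $w$ is uniform in $S_xM$, the variable $\tau=\sqrt{1-\langle\nabla r,w\rangle^2}$ has density $a_n\tau^{n-2}(1-\tau^2)^{-1/2}$ on $(0,1)$, where $a_n$ is a normalizing constant. Its second moment is $(n-1)/n$. Hence the average of $\psi_b$ over $S_xM$ equals $\ell(r/b)$, where $\ell(s)=-1$ for $s\le1$, while for $s>1$,

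$$\ell(s)=a_n\int_0^{1/s}\Big(\frac1{\sqrt{1-s^{-2}}}-\frac1{\sqrt{1-\tau^2}}\Big)\tau^{n-2}d\tau=\frac{a_n}{n-1}\int_0^{1/s}\frac{\tau^n\,d\tau}{(1-\tau^2)^{3/2}} .$$

Expanding the last integrand in a power series shows that $s^n\ell(s)$ is positive and strictly decreasing on $(1,\infty)$, and is $O(1/s)$ at infinity. By Fubini's theorem and an integration by parts,

$$\int_1^\infty\ell(s)s^{n-1}ds=\frac{a_n}{n(n-1)}\int_0^1\frac{1-\tau^n}{(1-\tau^2)^{3/2}}\,d\tau=\frac{a_n}{n-1}\int_0^1\frac{\tau^n\,d\tau}{\sqrt{1-\tau^2}}=\frac1n .$$

Consequently the function

$$G(s)=s^{-n}\int_s^\infty\ell(t)\,t^{n-1}dt$$

equals $1/n$ on $(0,1]$. On $(1,\infty)$ it is positive and decreasing, and it is $O(s^{-n-1})$ at infinity. It satisfies $-sG'=nG+\ell$. For $0<R\le\infty$ define

$$\Theta_R(b)=b^{-n}\int_{D(p,R)}G(r/b)\,d\mathrm{vol}.$$

If $R<\infty$, or if $V(b)=O(b^n)$, then $\Theta_R$ is finite and locally absolutely continuous. In this case, for almost every $b$,

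$$b\,\Theta_R'(b)=b^{-n}\int_{D(p,R)}\ell(r/b)\,d\mathrm{vol}=b^{-n}\int_{\mathcal G}\int_{\{r<R\}}\psi_b(\dot\gamma)\,dt\,d\gamma . \tag{5}$$

**Proposition 3.2.** *There are constants $c,C>0$, depending only on $n$, such that for all $p\in M$ and $0<b\le R<\infty$,*

$$c\le\frac{V(p,b)}{b^n}\le C\,\frac{V(p,R)}{R^n}.$$

The lower bound is due to Croke [C1].

*Proof.* For almost every $b<R/2$, Lemma 3.1, (4) and (5) give

$$\Theta_R'(b)\ge-\frac{V(2b)}{R\,b^n}\ge-\frac{\Theta_R(b)}{G(2)R}.$$

Hence for all $b<R/2$,

$$V(b)/b^n\le n\Theta_R(b)\le C\Theta_R(R/2)\le CV(R)/R^n .$$

For $b\ge R/2$ the upper bound is trivial. Letting $b\to0$ in the upper bound yields $V(R)/R^n\ge c$ for every $R$. ∎

We shall use the Wiener–Pitt Tauberian theorem [K, Chapter II]. Suppose that $h\in L^1(\mathbb R)$ has a nowhere vanishing Fourier transform, and that $f$ is bounded and slowly decreasing. The theorem states that if $(h*f)(t)\to A\int h$ as $t\to+\infty$, then $f(t)\to A$.

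*Proof of Theorem 1.4.* Put $\nu(b)=V(b)/(\omega_nb^n)$. If $\liminf_{b\to\infty}\nu(b)=\infty$ there is nothing to prove. Otherwise $\nu$ is bounded, by Proposition 3.2. Write $\Theta=\Theta_\infty$. By (5) and Lemma 3.1,

$$b\,\Theta'(b)=b^{-n}\int_{\mathcal G}\mathcal A_b(\gamma)\,d\gamma\ge0 . \tag{6}$$

By Fubini's theorem,

$$\Theta(b)=\int_1^\infty\nu(bs)\,H(s)\,\frac{ds}s,\qquad H(s)=\omega_n\big(ns^nG(s)+s^n\ell(s)\big).$$

Thus $\Theta$ is bounded and non-decreasing, with $\Theta(0+)=\int_1^\infty H(s)\,ds/s$.

The function $t\mapsto H(e^t)$ is positive, integrable and strictly decreasing on $(0,\infty)$. Hence $\int_0^\infty H(e^t)\sin(\xi t)\,dt>0$ for all $\xi>0$, and its Fourier transform has no real zeros. The function $\nu(e^t)$ is slowly decreasing, since $\nu(e^{t+s})\ge e^{-ns}\nu(e^t)$ for $s>0$. By the Wiener–Pitt theorem,

$$\lim_{b\to\infty}\nu(b)=\Theta(\infty)/\Theta(0+)\ge1 .$$

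Suppose that the limit equals one. Then $\Theta$ is constant. By (6), almost every $\gamma$ satisfies $\mathcal A_b(\gamma)=0$ for almost every $b$. Fix such a $\gamma$ and let $b_0=d(p,\gamma)$. Applying Lemma 3.1 with $b\nearrow b_0$ and with $b\searrow b_0$, we see that $\beta\equiv b_0^2$ along $\gamma$.

The function $\rho=r^2/2$ is smooth on $M$, and $\beta=2\rho-\dot\rho^2$. Differentiating, we find that

$$\langle\nabla\rho,w\rangle\,\big(1-\nabla^2\rho(w,w)\big)=0$$

for almost every $w\in SM$. By continuity, $\nabla^2\rho$ is the metric tensor. In polar coordinates the metric is $dr^2+g_r$, and this identity reads $\partial_rg_r=2g_r/r$. Hence $g_r/r^2$ is the round metric, and $M$ is isometric to $\mathbb R^n$. The converse is clear. ∎

## 4 Averaging along geodesics

For a Lipschitz function $f$ on $M$, a time $T>0$ and $w\in SM$, define

$$A_Tf(w)=\frac{f(\gamma_w(T))-f(\gamma_w(0))}T,\qquad \operatorname{Var}_Tf(w)=\frac1T\int_0^T\big((f\circ\gamma_w)'-A_Tf(w)\big)^2dt .$$

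**Lemma 4.1.** *Let $f$ be $1$-Lipschitz and $C^1$ outside a finite set. Let $W$ be a Lipschitz function on $M$ with $W$ and $|\nabla W|$ integrable. Then*

$$\Big|\int_{SM}W\big[(A_Tf)^2+\operatorname{Var}_Tf\big]d\mu-\frac1n\int_MW|\nabla f|^2\Big|\le T\int_M|\nabla W| .$$

*Proof.* The expression in brackets is the average of $\langle\nabla f,\dot\gamma_w(t)\rangle^2$ over $t\in[0,T]$. By the invariance of $\mu$,

$$\int W(\gamma_w(0))\,\langle\nabla f,\dot\gamma_w(t)\rangle^2d\mu=\int W(\gamma_w(-t))\,\langle\nabla f,w\rangle^2d\mu .$$

Again by invariance, $\int|W(\gamma_w(-t))-W(\gamma_w(0))|\,d\mu\le t\int|\nabla W|$. Finally, the fiber average of $\langle\nabla f,w\rangle^2$ is $|\nabla f|^2/n$. ∎

**Proposition 4.2.** *Suppose that a net in $\mathbb R^n$ embeds isometrically in $M$, and that $\log V(p,r)=o(r)$. Then $V(p,r)=O(r^n)$.*

*Proof.* We use the notation of Section 2, and may take $p=0$. Constants may depend on $M$ and $L$. Let $\phi=(B_{e_1},\dots,B_{e_n})$, so that $\phi(q)=q$ on $L$. By Proposition 2.3, for all $x,y\in M$ and $u\in S^{n-1}$,

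$$\big||\phi(x)-\phi(y)|-d(x,y)\big|\le C,\qquad |B_u(x)-\langle u,\phi(x)\rangle|\le C .$$

Let $T\ge1$ and $\xi=A_T\phi:SM\to\mathbb R^n$. Then

$$|\xi|=1+O(1/T),\qquad A_TB_u=\langle u,\xi\rangle+O(1/T),\qquad |\xi(w)+\xi(-w)|\le C/\sqrt T. \tag{7}$$

The last estimate follows from the parallelogram law, since $|\xi(w)-\xi(-w)|\ge2-C/T$.

For $W$ as in Lemma 4.1 put $\mathcal E(W)=T\int|\nabla W|+T^{-1}\int|W|$. If $u_1,\dots,u_n$ is an orthonormal basis, then $\sum_i(A_TB_{u_i})^2=1+O(1/T)$. Apply Lemma 4.1 to each $B_{u_i}$ with the weight $|W|$, and sum over $i$. This gives

$$\int|W|\operatorname{Var}_TB_u\,d\mu\le C\mathcal E(W)$$

for every unit vector $u$. Applying the lemma with the weight $W$ now shows that $\big|\int W(\langle u,\xi\rangle^2-1/n)\,d\mu\big|\le C\mathcal E(W)$. By polarization,

$$\Big|\int W\Big(\xi_i\xi_j-\frac{\delta_{ij}}n\Big)d\mu\Big|\le C\mathcal E(W). \tag{8}$$

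On $\mathbb R^n$ let $\kappa(y)=\sqrt{1+|y|^2}$ and $f=-(1+\kappa)e^{-\kappa}$. Then $\nabla f=ye^{-\kappa}$, and the derivatives of $f$ of order at most three are $O(\kappa e^{-\kappa})$. For $0<\lambda<1$ set

$$Z(\lambda)=\int_Me^{-\kappa(\lambda\phi)},\qquad Y(\lambda)=\int_M\kappa(\lambda\phi)\,e^{-\kappa(\lambda\phi)} .$$

These integrals are finite by the growth assumption. Direct differentiation gives

$$\int_M(\Delta f)(\lambda\phi)=nZ+\lambda Z',\qquad Y\le Z-\lambda Z' .$$

Take $T=\lambda^{-4/5}$. By the invariance of $\mu$,

$$\int_{SM}\big[f(\lambda\phi+\lambda T\xi)-f(\lambda\phi)\big]d\mu=0 .$$

Expand the integrand by Taylor's formula. By the symmetry $w\mapsto-w$ and (7), the linear term integrates to $O(\lambda\sqrt T\,Y)$. The cubic remainder integrates to $O((\lambda T)^3Y)$. By (8) with $W=(\partial_{ij}f)(\lambda\phi)$, the quadratic term integrates to

$$\frac{(\lambda T)^2}{2}\Big[\frac{nZ+\lambda Z'}n+O\big((\lambda T+1/T)\,Y\big)\Big].$$

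Dividing by $(\lambda T)^2$, we obtain

$$|nZ+\lambda Z'|\le C\lambda^{1/5}(Z-\lambda Z').$$

For small $\lambda$ this implies $(\log(\lambda^nZ))'\ge-C\lambda^{-4/5}$, so $\lambda^nZ(\lambda)$ stays bounded as $\lambda\to0$. Since $V(0,r)\le CZ(1/r)$, the proposition follows. ∎

## 5 Linking numbers

In this section we obtain a crude volume bound in dimensions two and three, with no growth assumption. When $n=3$, write $\operatorname{lk}(\gamma,\Gamma)$ for the linking number of a complete geodesic $\gamma$ with a closed curve $\Gamma$. This is the intersection number of $\gamma$ with any compact $2$-chain bounded by $\Gamma$. We set it to zero if $\gamma$ meets $\Gamma$.

**Lemma 5.1.** *If $M$ is straight and three-dimensional, then for every closed, piecewise smooth curve $\Gamma$,*

$$4\pi\int_{\mathcal G}\operatorname{lk}(\gamma,\Gamma)^2\,d\gamma\le\operatorname{Length}(\Gamma)^2 .$$

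*Proof.* We first show that every smooth, compactly supported $1$-form $\alpha$ satisfies

$$4\pi\int_{\mathcal G}\Big(\int_\gamma\alpha\Big)^2d\gamma\le\Big(\int_M|d\alpha|\Big)^2 . \tag{9}$$

Write $\rho(x,y)$ for the distance function. Off the diagonal of $M\times M$, consider the closed $2$-form $\Omega=d_xd_y\rho$.

Let $y=\exp_x(tw)$, and use oriented, parallel, orthonormal frames along $\gamma_w$ whose first vector is $\dot\gamma_w$. Let $J$ be the $2\times2$ matrix of normal Jacobi fields with $J(0)=0$ and $J'(0)=\mathrm{Id}$. Then $\det J>0$. Since $\nabla_x\rho=-w$, the form $\Omega$ involves only the normal directions, and its matrix is $-J^{-1}$.

Also $d\mathrm{vol}(y)=\det J\,dt\,dw$, where $dw$ has total mass $4\pi$. Hence, with a fixed sign,

$$\int_{M\times M}\alpha_x\wedge\alpha_y\wedge\Omega^2=\pm8\pi\int_{SM}\int_0^\infty\alpha(w)\,\alpha(\dot\gamma_w(t))\,dt\,d\mu=\pm4\pi\int_{\mathcal G}\Big(\int_\gamma\alpha\Big)^2d\gamma ,$$

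where we used (3).

We have $d(d_y\rho)=\Omega=-d(d_x\rho)$, and a form of degree four in $x$ or in $y$ vanishes. Apply Stokes' theorem on $\{\rho>\varepsilon\}$ to the two forms

$$\alpha_x\wedge\alpha_y\wedge d_x\rho\wedge\Omega\qquad\text{and}\qquad \alpha_x\wedge d\alpha_y\wedge d_x\rho\wedge d_y\rho .$$

On the support of these forms, $\{\rho=\varepsilon\}$ has measure $O(\varepsilon^2)$ and $|\Omega|=O(1/\varepsilon)$ there. So the boundary terms tend to zero, and

$$\int\alpha_x\wedge\alpha_y\wedge\Omega^2=-\int\alpha_x\wedge d\alpha_y\wedge d_x\rho\wedge\Omega=\int d\alpha_x\wedge d\alpha_y\wedge d_x\rho\wedge d_y\rho .$$

Since $|d_x\rho|=|d_y\rho|=1$, inequality (9) follows.

Now identify $M$ with $\mathbb R^3$ by a diffeomorphism, and let $\Sigma$ be the cone over $\Gamma$. Convolving the current $\Sigma$ with a smooth probability density supported in $\{|z|\le\varepsilon\}$ yields a smooth, compactly supported $1$-form $\alpha_\varepsilon$. Up to sign, $d\alpha_\varepsilon$ is the corresponding average of the translates $\Gamma+z$. Hence

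$$\limsup_{\varepsilon\to0}\int_M|d\alpha_\varepsilon|\le\operatorname{Length}(\Gamma).$$

If $\gamma$ misses $\Gamma$, then $\int_\gamma\alpha_\varepsilon=\pm\operatorname{lk}(\gamma,\Gamma)$ for small $\varepsilon$. The lemma follows from (9) and Fatou's lemma. ∎

For the rest of this section and in the next one, we assume that the rescaled manifolds $M_k=(M,d/r_k)$, based at $p$, converge to $\mathbb R^n$. Distances and volumes are measured in $M_k$, and $o(1)$ refers to $k\to\infty$.

Let $\pi_k:M_k\to\mathbb R^n$ be Gromov–Hausdorff approximations with $\pi_k(p)=0$. For $u\in S^{n-1}$ choose $y_{k,u}\in M_k$ with $\pi_k(y_{k,u})=\rho_ku+o(1)$, where $\rho_k\to\infty$ sufficiently slowly. Put

$$f_u=d(y_{k,u},p)-d(y_{k,u},\cdot),\qquad f_i=f_{e_i},\qquad \phi=(f_1,\dots,f_n).$$

On every ball $D(p,R)$ of fixed radius, $f_u=\langle u,\pi_k\rangle+o(1)$. For large $k$, the function $f_u$ is smooth on this ball and $|\nabla f_u|=1$. Uniformly on this ball,

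$$|\phi(x)-\phi(x')|=d(x,x')+o(1),\qquad f_u=\langle u,\phi\rangle+o(1). \tag{10}$$

Moreover, $\phi(D(p,R))$ is $o(1)$-dense in the Euclidean ball of radius $R$.

**Proposition 5.2.** *If $n\le3$, then the volume of $D(p,1)$ in $M_k$ is bounded as $k\to\infty$.*

*Proof.* Let $K$ be a positive integer and $Q=[-4K,4K]^n$. By (10) and Lemma 2.2, for large $k$ there is a continuous map $\Phi:Q\to M_k$ with the following properties:

- its image lies in a ball around $p$ whose radius is independent of $k$;
- $|\phi(\Phi(y))-y|\le C_0$ for all $y\in Q$;
- each edge of the grid $\mathbb Z^n$ goes to a geodesic segment of length at most $C_0$.

Here $C_0\ge2$ is an integer independent of $K$. Fix $K=100C_0$, and let $Q_i=\{y\in Q : |y_i|\le K\}$.

Let $\gamma$ be a geodesic with $x=\gamma(0)\in\overline D(p,1)$. The cycle $\Phi(\partial Q_i)$ lies in the annulus

$$A=\{K/2\le d(x,\cdot)\le7K\},$$

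which is a deformation retract of $M_k\setminus\{x\}$. The map $\phi$ sends $A$ into $\mathbb R^n\setminus\{0\}$, and $\phi\circ\Phi|_{\partial Q_i}$ is homotopic there to the inclusion. Hence $\Phi(\partial Q_i)$ has non-zero winding number around $x$.

If $n=2$, then $\gamma$ must meet the curve $\Phi(\partial Q_1)$, whose length is bounded. Crofton's formula gives $N(1)\le C$.

Let $n=3$. By (10), for large $k$ and every such $\gamma$ there is a unit vector $v$ with $|\phi(\gamma(t))-tv|\le2$ for $|t|\le7K$. Choose $i$ with $|v_i|$ maximal, and orient $\gamma$ so that $v_i>0$. Let $P_i$ be the face $\{y_i=K\}$ of $Q_i$.

Suppose that $\gamma(t)=\Phi(y)$ with $y\in\partial Q_i$. Then $|t|\le7K$ and $|y-tv|\le2C_0$. Hence $|y_j|\le|y_i|+4C_0<4K$ for $j\neq i$. So $y$ is interior to $P_i$ if $t>0$, and interior to the opposite face if $t<0$.

Thus $\gamma$ misses $\Gamma_i=\Phi(\partial P_i)$. Its intersection number with $\Phi(P_i)$ equals that of the ray $\gamma([0,\infty))$ with $\Phi(\partial Q_i)$. Up to sign this is the winding number, so $\operatorname{lk}(\gamma,\Gamma_i)\ne0$. The three curves $\Gamma_i$ have bounded length, and Lemma 5.1 gives $N(1)\le C$.

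In both cases the proposition follows from (4). ∎

## 6 Continuity of volume

We keep the notation of Section 5, and assume in addition that $\liminf_{r\to\infty} V(p,r)/r^n<\infty$ in $M$. This lower limit does not depend on $p$. By Proposition 3.2,

$$cr^n\le V(x,r)\le Cr^n\qquad\text{for all } x\in M,\ r>0. \tag{11}$$

We use the following theorem of Semmes [S, Theorem B.10]; see also [HK, Section 6]. A complete, connected, orientable $n$-manifold that is Ahlfors $n$-regular and linearly locally contractible supports a weak $(1,1)$-Poincaré inequality.

In our case, Ahlfors regularity is (11), and every ball is contractible in itself. Hence there are $C$ and $\Lambda\ge1$ such that every Lipschitz function $h$ satisfies

$$\int_{D(x,r)}|h-m|\le Cr\int_{D(x,\Lambda r)}|\nabla h|, \tag{12}$$

where $m$ is the mean of $h$ on $D(x,r)$. Both (11) and (12) hold in all $M_k$ with the same constants. Our goal is the following.

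**Proposition 6.1.** *The volume of $D(p,1)$ in $M_k$ is at most $\omega_n+o(1)$.*

We shall show that $\phi$ is injective and nearly volume preserving on most of this ball. For $u\in S^{n-1}$ put $h_u=f_u-\langle u,\phi\rangle$. This function is $(1+\sqrt n)$-Lipschitz.

**Lemma 6.2.** *For fixed $u$ and $R$ we have $\int_{D(p,R)}|\nabla h_u|^2=o(1)$.*

*Proof.* Let $W=\min\{1,(R+1-d(p,\cdot))_+\}$ and fix $0<T<1$. By (11), the integrals of $W$ and $|\nabla W|$ are bounded.

For an orthonormal basis $u_1,\dots,u_n$, (10) gives $\sum_i(A_Tf_{u_i})^2=1+o(1)$ over the support of $W$. Summing Lemma 4.1 over this basis yields

$$\int W\operatorname{Var}_Tf_{u_i}\,d\mu\le CT+o(1),$$

with $C$ independent of $T$. This applies to $f_u$ and to $f_1,\dots,f_n$. By the Cauchy–Schwarz inequality, the same bound holds for $h_u$.

By (10) we also have $A_Th_u=o(1)$ over the support of $W$. Lemma 4.1, applied to $h_u/(1+\sqrt n)$, now gives $\int W|\nabla h_u|^2\le CT+o(1)$. Since $T$ is arbitrary, the lemma follows. ∎

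For $\eta>0$ consider the finite set of directions

$$U_\eta=\{\cos\eta\;e_i\pm\sin\eta\;e_j : i\ne j\}.$$

**Lemma 6.3.** *Let $\eta>0$ be sufficiently small in terms of $n$, let $k$ be large, and let $x\in D(p,1)$. Suppose that*

$$|h_u(x')-h_u(x)|\le\eta^2d(x,x')\qquad\text{for all } u\in U_\eta \text{ and } x'\in\overline D(x,\sqrt n). \tag{13}$$

*Then $|\det d\phi_x|\ge1-C\eta$, where $C$ depends only on $n$. Moreover, $\phi(x')\ne\phi(x)$ whenever $0<d(x,x')<1/(2\sqrt n)$.*

*Proof.* For $y\in\mathbb R^n$ with $|y|\le1$, start at $x$ and follow the gradient flow of $f_1$ for time $y_1$, then that of $f_2$ for time $y_2$, and so on. Call the endpoint $s(y)$. The map $s$ is smooth, and the whole path lies in $\overline D(x,\sqrt n|y|)$.

Denote by $\Delta$ the increment of a function during the $i$-th step. Then $\Delta f_i=y_i$. For $j\ne i$ and $u=\cos\eta\,e_i\pm\sin\eta\,e_j$, we have $|\Delta f_u|\le|y_i|$. By (13), also $|\Delta h_u|\le2\sqrt n\,\eta^2|y|$. Therefore, for both signs,

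$$\big|\cos\eta\;y_i\pm\sin\eta\;\Delta f_j\big|\le|y_i|+2\sqrt n\,\eta^2|y| .$$

Choosing the sign for which the two terms on the left do not cancel, we get $|\Delta f_j|\le C\eta|y|$. Summing over the steps,

$$|\phi(s(y))-\phi(x)-y|\le C\eta|y|\le|y|/2 . \tag{14}$$

We have $ds_0(e_i)=\nabla f_i(x)$. So the differential of $\phi\circ s$ at $0$ is the Gram matrix of these gradients, and by (14) it is within $C\eta$ of the identity. This proves the determinant bound, and shows that $ds_0$ is invertible.

Since $\phi$ is $\sqrt n$-Lipschitz, (14) gives $d(x,s(y))\ge|y|/(2\sqrt n)$. Hence the winding number of $s|_{\{|y|=t\}}$ around $x$ is independent of $t\in(0,1]$. It equals $\pm1$ for small $t$, because $ds_0$ is invertible.

The image of the unit sphere avoids $D(x,1/(2\sqrt n))$, so every point $x'$ of this ball has the form $s(y)$. If $x'\ne x$ then $y\ne0$, and (14) shows that $\phi(x')\ne\phi(x)$. ∎

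*Proof of Proposition 6.1.* Fix a small $\eta>0$ and put $g=\sum_{u\in U_\eta}|\nabla h_u|$. For $\varepsilon>0$ let $E$ be the set of all $x\in D(p,1)$ with

$$\int_{D(x,r)}g\le\varepsilon r^n\qquad\text{for all } 0<r\le2\Lambda\sqrt n .$$

By the Vitali covering lemma, (11) and Lemma 6.2,

$$\operatorname{vol}(D(p,1)\setminus E)\le\frac C\varepsilon\int_{D(p,1+2\Lambda\sqrt n)}g=o(1). \tag{15}$$

We claim that every $x\in E$ satisfies (13), if $\varepsilon$ is small enough independently of $k$. Let $0<r=d(x,x')\le\sqrt n$, and let $m$ be the mean of $h_u$ on $D(x,2r)$. For $z\in\{x,x'\}$ put $a=|h_u(z)-m|$, so that $a\le3(1+\sqrt n)r$.

The ball around $z$ of radius $a/(3+3\sqrt n)$ is contained in $D(x,2r)$, and on it $|h_u-m|\ge a/2$. By (11) and (12),

$$a^{n+1}\le C\int_{D(x,2r)}|h_u-m|\le C\varepsilon r^{n+1}.$$

Hence $|h_u(x')-h_u(x)|\le C\varepsilon^{1/(n+1)}r$, which proves the claim. Fix such an $\varepsilon$.

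For large $k$, the map $\phi$ is injective on $E$. Indeed, Lemma 6.3 separates points at distance less than $1/(2\sqrt n)$, and (10) separates all other pairs. By (10), the set $\phi(E)$ lies in a ball of radius $1+o(1)$. The area formula gives

$$(1-C\eta)\operatorname{vol}(E)\le\omega_n+o(1).$$

Combine this with (15), let $k\to\infty$, and then let $\eta\to0$. ∎

*Proof of Theorem 1.5.* If $n\le3$, then $\liminf V(p,r)/r^n<\infty$ by Proposition 5.2. So Proposition 6.1 applies in both cases. In the original metric it reads

$$\limsup_{k\to\infty}\frac{V(p,r_k)}{\omega_nr_k^n}\le1 .$$

By Theorem 1.4, the manifold $M$ is isometric to $\mathbb R^n$. ∎

*Proof of Theorems 1.1 and 1.3.* By Propositions 2.1 and 2.3, the manifold $M$ is straight and its rescalings converge to $\mathbb R^n$. Hence Theorem 1.3 follows from Theorem 1.5. Since nets satisfy (1), case (a) of Theorem 1.1 is included. Case (b) follows from Theorem 1.3 and Proposition 4.2. ∎

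*Proof of Corollary 1.2.* Suppose that such an embedding exists. After passing to a connected component and multiplying by a Euclidean factor, we may assume that the target is connected and three-dimensional. By Theorem 1.1 it is isometric to $\mathbb R^3$. However, $X$ contains five affinely independent points. Their mutual distances determine a Gram matrix of rank four, so they cannot be placed isometrically in $\mathbb R^3$. ∎
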